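# Billiard stars and the strong Viterbo conjecture for planar Lagrangian products

Claude

*Autonomous unpublished manuscript*

**Abstract.** We bound the Gromov width of every Lagrangian product of two planar convex bodies from below by the lengths of inscribed star polygons. It follows that all normalized symplectic capacities agree on $K\times Q$ when $K$ is arbitrary and $Q$ is an ellipse or has three pairwise antipodal boundary points. This proves the conjectured bound $1/2\pi$ in Wetzel's worm problem. It also lowers the constant in the general planar Viterbo inequality from about $1.414$ to $1.181$.

## 1. Introduction

Let $K,Q\subset\mathbb R^2$ be convex bodies, with areas $|K|$ and $|Q|$. Measure lengths by $\|v\|=\max_{p\in Q}\langle p,v\rangle$. The Ekeland–Hofer–Zehnder capacity $c=c(K\times Q)$ is the least length of a closed polygon that cannot be translated into the interior of $K$ [AO, ABKS, R3].

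The Gromov width $c_G$ satisfies $c_G\le c$ and $c_G^2\le 2|K||Q|$. By [AEK], $c$ equals the cylindrical capacity. So $c_G=c$ holds exactly when all normalized capacities agree on $K\times Q$, as the *strong Viterbo conjecture* predicted. This equality implies the *Viterbo inequality*
$$c(K\times Q)^2\le 2|K||Q|.\tag{1}$$

### Previous results

- Haim-Kislev and Ostrover [HO] disproved (1) with two regular pentagons. They showed that $\kappa=\sup c^2/(2|K||Q|)$ is at least $(3+\sqrt5)/5\approx1.047$. The best upper bound was $(1-2.6\cdot10^{-7})\sqrt2$, from an observation of Ostrover recorded in [BMP].
- For arbitrary $K$, inequality (1) was known when $Q$ is a triangle [Ba] or a trapezoid [R2]. Balitskiy, Mitrofanov and Polyanskii [BMP] proved it for quadrilaterals and affinely regular hexagons. It also holds when both factors are centrally symmetric [AKO], and for convex bodies in $\mathbb R^4$ with quaternion symmetry [CT].
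- The equality $c_G=c$ was known for special products, through toric models or explicit embeddings; see for example [Ra, ORT, R2].
- When $Q$ is a disc, (1) says that a convex set containing a translate of every closed curve of length $1$ has area at least $1/2\pi\approx0.15915$. Rudolf [R1] stated this as a conjecture. The best lower bound was Wetzel's $0.15544$ from 1973 [We]. There are such sets of area at most $0.16526$ [BC].

### New results

A *parametrization* is a continuous $2$-periodic map $\gamma:\mathbb R\to\partial K$ that runs once counterclockwise per period, possibly with pauses. A *positive $k$-star* is a closed polygon with vertices $\gamma(x_j)$, where
$$x_0\le x_1\le\dots\le x_{2k+1}=x_0+2k,\qquad x_{j+1}-x_j\le1 .$$
A *negative $k$-star* is a positive one traversed backwards. Thus $1$-stars are triangles and $2$-stars are pentagrams.

**Theorem A.** *Let $K,Q\subset\mathbb R^2$ be convex bodies. Suppose that, for some parametrization and all $k\ge1$, every positive or negative $k$-star has length at least $k\ell$, where $\ell>0$. Then $c_G(K\times Q)\ge\ell$. In particular, $2|K||Q|\ge\ell^2$.*

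Two boundary points are *antipodal* if they have opposite outer normals. If $\gamma(x)$ and $\gamma(x+1)$ are always antipodal, all $1$-stars have length at least $c$. So a short star with five or more vertices is the only possible obstruction to $c_G=c$.

Call a convex body *three-cornered* if it has three pairwise antipodal boundary points.

**Theorem B.** *If $Q$ is an ellipse or is three-cornered, then $c_G(K\times Q)=c(K\times Q)$ for every convex body $K\subset\mathbb R^2$. Hence all normalized capacities agree on $K\times Q$, and (1) holds.*

The three-cornered bodies form an infinite-dimensional class. It includes:

- triangles, Reuleaux triangles, and squares with one corner cut off;
- hexagons with parallel opposite sides (take alternate vertices);
- quadrilaterals (both diagonals, and at least one side from each opposite pair, join antipodal points).

So Theorem B contains the Viterbo inequalities of [BMP], and proves (1) for the truncated squares and centrally symmetric hexagons left open there. It also shows that each equality case found there is filled by one symplectic ball, up to arbitrarily small volume.

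Taking $Q$ to be the unit disc gives Rudolf's conjecture.

**Corollary C.** *A convex translation cover for closed curves of length $1$ has area at least $1/2\pi$. Equivalently, every convex table $K$ has a closed generalized Euclidean billiard orbit of length at most $\sqrt{2\pi|K|}$.*

**Corollary D.** *We have $\kappa<1.181$. If one factor is centrally symmetric, then $c^2/(2|K||Q|)<1.061$.*

We do not determine $\kappa$ or the exact constant in Wetzel's problem.

Section 2 deduces Theorem B and Corollary D from Theorem A. Section 3 proves a packing theorem for stars. Section 4 derives the area bound in Theorem A, which already suffices for (1) and both corollaries. Section 5 embeds the balls.

The packing argument adapts the ideas behind Lins' theorem [Li] and Ivanov's Finsler version of Pu's inequality [Iv]. It also uses Dilworth truncation and the zero–one principle for sorting networks. The comparison of domains through their return maps is in the spirit of [ABHS, Ed].

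## 2. Stars

Let $\mathbb A=\{0\le y-x\le2\}/(2,2)\mathbb Z$, and put $F(x,y)=\|\gamma(y)-\gamma(x)\|$. This function vanishes on $\partial\mathbb A$. The triangle inequality at the crossing point of two chords gives the *Monge inequality*
$$F(x,y)+F(x',y')\ge F(x,y')+F(x',y)\qquad(x\le x'\le y\le y'\le x+2).\tag{2}$$

We identify a star with its sequence $(x_j)$; its length is $\sum F(x_j,x_{j+1})$. Negative stars are the sequences $(2j-x_j)$ with $(x_j)$ positive, so their steps lie in $[1,2]$. The reflection $F^\dagger(x,y)=F(-x,2-y)$ exchanges the two kinds. We allow $0$-stars, which have length $0$. A *digon* is a degenerate $1$-star $(x,x+1,x+2,x+2)$.

The *defects* $1-(x_{j+1}-x_j)$ of a positive star are nonnegative and sum to $1$. Deleting both endpoints of a side therefore turns a $k$-star into a $(k-1)$-star.

**Lemma 1.** *If a side has step $1$, deleting its endpoints shortens the star by at least the length of the digon on that side.*

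*Proof.* For a positive star with $x_{j+1}=x_j+1$, apply (2) to $x_j-1\le x_{j-1}\le x_{j+2}-2\le x_j$, and add $F(x_j,x_j+1)$ to both sides. For negative stars use $F^\dagger$. ∎

Suppose now that $\gamma(x)$ and $\gamma(x+1)$ are always antipodal. Then every $1$-star has length at least $c$. Indeed, if its translate by $v$ lay in the interior of $K$, all outer normals $\nu$ at its vertices would satisfy $\langle\nu,v\rangle<0$. The boundary points with this property form an arc without antipodal pairs. Such an arc cannot contain all the vertices of a $1$-star.

### Theorem B for three-cornered bodies

The symplectic map $(q,p)\mapsto(p,-q)$ lets us assume that $K$ is the three-cornered factor. Let its corners be $P_i$, $i\in\mathbb Z/3$, in counterclockwise order.

Let $\gamma$ pause at $P_i$ on $[\frac{2i}3,\frac{2i+1}3]$ and move to $P_{i+1}$ on $I_i=[\frac{2i+1}3,\frac{2i+2}3]$. The points antipodal to $P_i$ form an arc that contains the other two corners and misses $P_i$. Hence $\gamma(x)$ and $\gamma(x+1)$ are always antipodal.

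Consider a positive $k$-star with $k\ge2$, traversed in either direction. A parameter inside a pause can be increased, without changing the polygon, until it reaches some $I_i$ or some step equals $1$.

Suppose no step ever equals $1$. Then all parameters end up in $\bigcup I_i$, and each step raises the index $i$ by at most one. This gives $3k\le2k+1$, which is false. So Lemma 1 applies, and by induction the length is at least $kc$. Apply Theorem A. ∎

### Theorem B for ellipses

By linear invariance, let $Q$ be the unit disc. By continuity of capacities on convex bodies, let $K$ be smooth with positive curvature. Scale so that $c=2$, and let $\gamma(x)$ have outer normal $e^{i\pi x}$.

Suppose some $k$-star is shorter than $2k$. Take the least such $k$, so $k\ge2$, and a shortest positive $k$-star $(q_j)$. By Lemma 1 all its defects are positive. It is therefore a critical point of length, that is, a billiard orbit. We will find a side such that deleting its endpoints saves length at least $2$. This contradicts the choice of $k$.

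Three consecutive defects sum to less than $1$. So $q_j,q_{j+1},q_{j-1},q_{j+2}$ occur in this cyclic order. Hence the angles of incidence $\alpha_j$ are positive, and the two sides adjacent to any side cross. The defect of $q_jq_{j+1}$ is $(\alpha_j+\alpha_{j+1})/\pi$, so $\sum\alpha_j=\pi/2$. Put $\varepsilon=\min\alpha_j$.

At a vertex $q_j$ write
$$L_\pm=|q_j-q_{j\pm1}|,\qquad\sigma_\pm=\alpha_j+\alpha_{j\pm1},\qquad\omega=\tfrac\pi2-\alpha_{j-1}-\alpha_j-\alpha_{j+1}.$$
There are at least five vertices, so $\sigma_\pm,\omega\in[2\varepsilon,\pi/2)$. We claim that
$$L_-\cos\alpha_{j-1}\sin\sigma_++L_+\cos\alpha_{j+1}\sin\sigma_-\ge\cos(\omega-\varepsilon).\tag{3}$$
The tangents at $q_{j-1},q_j,q_{j+1}$ bound a triangle containing $K$, with base angles $\sigma_\pm$. If $H$ is its height, the left side of (3) equals $H\sin(\sigma_-+\sigma_+)=H\cos(\omega-\alpha_j)$.

- The doubled altitude does not fit in the interior of $K$, so $H\ge1$. This proves (3) when $\omega\ge\alpha_j$.
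- If $\omega<\alpha_j$, the triangle is acute. Its orthic triangle does not fit either, and has perimeter $2H\sin(\sigma_-+\sigma_+)$. So the left side of (3) is at least $1$.

A side of length $L$ with end angles $\alpha,\alpha'$ forms a triangle with the crossing point of its two neighbours. This triangle has base angles $2\alpha,2\alpha'$ and semiperimeter
$$P=\frac{L\cos\alpha\cos\alpha'}{\cos\sigma},\qquad\sigma=\alpha+\alpha'.$$
At a vertex with $\alpha_j=\varepsilon$, inequality (3) becomes
$$P_-\cos\sigma_-\sin\sigma_++P_+\cos\sigma_+\sin\sigma_-\ge\cos\varepsilon\,\sin(\sigma_-+\sigma_+).$$
So some side has $P\ge\cos\varepsilon$. Fix this side.

Let $r,s$ be the lengths of the parts of its two neighbours beyond their crossing point. Deleting its endpoints saves
$$2P+r+s-\sqrt{(r+s)^2-4rs\sin^2\sigma}\ \ge\ 2P+\min(r,s)\sin^2\sigma .\tag{4}$$
We may assume $P<1$, and write $1-P=u(1-\cos\varepsilon)$ with $0<u\le1$.

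Let the side be $q_jq_{j+1}$, so that $L_-=r+L_+\sin2\alpha_{j+1}/\sin2\sigma$. Substitute this in (3), using the identities
$$\cos\alpha_{j-1}=\sin(\sigma+\omega),\qquad\sin\alpha_{j+1}\cos\alpha_{j-1}+\cos\sigma\sin\sigma_-=\cos\alpha_j\cos\omega .$$
We obtain
$$r\sin\sigma\sin(\sigma+\omega)\ge\cos(\omega-\varepsilon)-P\cos\omega\ge u\sin\varepsilon\sin\omega .$$
The last inequality is affine in $u$ and holds at $u=0$ and $u=1$. Therefore
$$r\sin^2\sigma\ge\frac{u\sin\varepsilon}{\cot\sigma+\cot\omega}\ge\frac u2\sin\varepsilon\tan2\varepsilon\ge2u\sin\varepsilon\tan\frac\varepsilon2=2(1-P).$$
The same argument at $q_{j+1}$ gives the same bound for $s$. So the saving (4) is at least $2$, as required. Theorem A now applies with $\ell=c$. ∎

### Proof of Corollary D

We may assume that $Q$ is smooth and strictly convex. By Tammela's theorem [Ta], every centrally symmetric planar convex body fills at least the fraction $0.8926$ of some circumscribed centrally symmetric hexagon. Let $H_0$ be such a hexagon for $Q-Q$. Let $H$ be the hexagon circumscribed about $Q$ with the same side directions, so that $H-H\subset H_0$.

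For a convex body $L$ we have $|L-L|=2|L|+2V(L,-L)$, and the mixed area $V$ is monotone. Hence
$$2(|H|-|Q|)\le|H_0|-|Q-Q|\le0.1204\,|Q-Q| .$$
The set $H\setminus Q$ consists of six corner regions. Add to $Q$ the alternating triple of smaller total area. The result $Q'$ is convex and three-cornered.

The Rogers–Shephard inequality $|Q-Q|\le6|Q|$ gives $|Q'|\le1.1806\,|Q|$. If $Q$ is symmetric, then $|H|\le1.1204\,|Q|$, so $|Q'|\le1.0602\,|Q|$. Finally,
$$c(K\times Q)^2\le c(K\times Q')^2\le2|K||Q'| .\qquad∎$$

## 3. Packing stars

In this section we multiply the parameter by an integer $n\ge2$, so the period is $2n$.

Half-integers are called *gaps*. An *arc* is a pair of gaps $(a,b)$ with $0<b-a<2n$. A *circulation* $\mu$ is a periodic system of nonnegative weights on arcs such that the same total weight $v(g)$ starts and ends at each gap $g$. Its weight per period is $|\mu|$.

Let $\mathcal M$ be the set of periodic functions $D(i,j)$ on integer pairs with $0\le j-i\le2n$ that vanish on the boundary and satisfy
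$$\mu_D(i+\tfrac12,j+\tfrac12):=D(i,j)+D(i+1,j+1)-D(i,j+1)-D(i+1,j)\ge0$$
for $0<j-i<2n$. Telescoping shows that $\mu_D$ is a circulation, with
$$v(i+\tfrac12)=D(i,i+1)+D(i+1,i+2n).\tag{5}$$

Conversely, for a circulation $\mu$ put $N_\mu(i,j)=\mu\{(a,b):a<i,\ j<b\}$. The number $\rho(\mu)=N_\mu(i,i)$ does not depend on $i$. It equals the total weighted length of the arcs per period, divided by $2n$. The function
$$D_\mu(i,j)=\rho(\mu)\Big(1-\frac{j-i}{2n}\Big)-N_\mu(i,j)$$
lies in $\mathcal M$ and has circulation $\mu$.

Two functions with the same circulation differ by a *gauge* $g(j)-g(i)$, with $g$ periodic. Gauges do not change the lengths of closed polygons. We write $D'\preceq D$ if $D'\le D$ after adding a gauge.

A star with vertices in gaps is *proper* if it is a digon, or if $k\ge1$ and no step equals $n$. Its nontrivial sides form a circulation.

**Theorem 2.** *Let $D\in\mathcal M$. Suppose that every $k$-star with integer vertices has length at least $k\ell$, and that $D(0,n)+D(n,2n)=\ell$. Then there is a nonnegative combination $\mu=\sum\tau_SS$ of proper stars with*
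$$D_\mu\preceq D\qquad\text{and}\qquad\sum\tau_Sk(S)=\ell .$$

The functions in $\mathcal M$ that lie below $D$ and satisfy the star inequalities form a compact set, because $D'(i,j)+D'(j,i+2n)\ge0$ for $D'\in\mathcal M$. So we may assume that $D$ is a minimal such function. The digon at $0$ still has length $\ell$.

Split $\mu_D=\mu^++\mu^0+\mu^-$ according to whether $b-a$ is less than, equal to, or greater than $n$.

**Lemma 3.** *Each of $\mu^+,\mu^0,\mu^-$ is a circulation.*

*Proof.* For $|s-t|\le n$ put
$$A_0(s,t)=D(s,t+n)-\ell/2,\qquad A_1(s,t)=A_0(s+n,t+n).$$
Then $\delta(t)=A_0(t,t)+A_1(t,t)$ is nonnegative and $n$-periodic, and $\delta(0)=0$.

The substitution $t_m=x_m-mn$ turns $k$-stars into monotone sequences with $t_{m+2k+1}=t_m\pm n$. Their steps alternate between types $0$ and $1$. The star inequalities become
$$\sum_{m=0}^{2k}A_{m\bmod2}(t_m,t_{m+1})\ge-\ell/2 .\tag{6}$$

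Let $M(s,t)=\alpha(s)+\beta(t)$ be the function of this form that agrees with $A_1$ at all pairs $(t,t)$ and $(t+1,t)$. Summing Monge inequalities gives $M\ge A_1$. The function $E(s,t)=A_0(s,t)+M(t,s)$ satisfies the Monge inequalities, and $E(t,t)=\delta(t)$.

Let $U=\{1,\dots,n-1\}+2n\mathbb Z$. Regard $(s,t)$ as an oriented interval of integers, and define
$$\hat E(s,t)=\min\sum_iE(s_i,t_i).$$
The minimum is over families of disjoint subintervals, with the same orientation, that cover all points of the interval outside $U$. Single points and the empty family are allowed. Put $\hat A_0(s,t)=\hat E(s,t)-M(t,s)$, and let $\hat D\le D$ be the corresponding function.

*The function $\hat D$ satisfies the Monge inequalities.* Let $I,I'$ be intersecting intervals with the same orientation, and take optimal families for both. Repeatedly replace two intersecting, non-nested members by their union and intersection. This preserves covering multiplicities and does not increase the sum.

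At the end, the maximal members form an allowed family for $I\cup I'$, and the remaining members form one for $I\cap I'$. This proves the inequality for every unit square except those with corners $(t,t)$ and $(t+1,t+1)$. For these there are two cases.

- If $t,t+1\notin U$, the diagonal values are unchanged and the other two have not increased.
- Otherwise both diagonal values of $\hat E$ are $0$, since $\delta(0)=\delta(n)=0$. The other two are then at most $0$.

*The function $\hat D$ satisfies (6).* For a nonempty optimal family, listed in order,
$$\hat A_0(s,t)=\sum_{i=1}^rA_0(s_i,t_i)+\sum_{i<r}M(t_i,s_{i+1})+[M(s,s_1)-M(s,s)]+[M(t_r,t)-M(t,t)].$$
For the empty family, $\hat A_0(s,t)=M(s,t)-M(s,s)-M(t,t)$.

Since $M\ge A_1$, the value $\hat A_0(s,t)$ is at least the cost of a monotone alternating path from $s$ to $t$, with the following correction. The path has a type $1$ step at an endpoint $p$ only if $p\in U$, and in that case $A_1(p,p)$ is subtracted. The same holds for $\hat A_1$, with the types exchanged and $U+n$ in place of $U$.

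Make these replacements along a star. The sets $U$ and $U+n$ are disjoint, so at most one correction occurs at each vertex. Where one occurs, two steps of the same type $i$ meet. Merge them using
$$A_i(p',p)+A_i(p,p'')-A_i(p,p)\ge A_i(p',p'').$$
The result is again a star, so (6) holds for $\hat D$. The case $k=0$ shows that $\hat D$ vanishes on the boundary.

*Conclusion.* By minimality, $\hat E=E$. Thus $\delta=0$ on $U$, and hence everywhere. Covering by single points now gives
$$0\ge E(t+1,t)=A_0(t+1,t)+A_1(t,t)+A_1(t+1,t+1)-A_1(t+1,t).$$
The right sides for $t$ and $t+n$ add up to $\delta(t)+\delta(t+1)=0$, so both vanish.

By telescoping, the $\mu^+$-weight leaving the gap $t+\frac12$ minus the weight entering it is
$$[A_0(t+1,t)-A_0(t,t)]-[A_1(t+1,t)-A_1(t+1,t+1)]=E(t+1,t)=0 .$$
So $\mu^+$ is a circulation. By reflection so is $\mu^-$, and hence so is $\mu^0$. ∎

In particular, $\mu^0$ is a combination of digons. Put $f^+=\rho(\mu^+)$, $f^0=\rho(\mu^0)$ and $f^-=|\mu^-|-\rho(\mu^-)$.

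Suppose all arcs of a circulation $\nu$ have length at least $n$. Then $N_\nu(i,j)=\rho(\nu)-\nu\{i<b<j\}$ for $j-i\le n$. So a positive $k$-star has $D_\nu$-length $k(|\nu|-\rho(\nu))$. Its $D$-length is therefore
$$k(f^++f^0+f^-)+f^+-\sum_jN_{\mu^+}(x_j,x_{j+1}).$$
The digon $(0,n,2n,2n)$ gives $f^++f^0+f^-=\ell$. Hence $\nu=\mu^+$ satisfies
$$\sum_jN_\nu(x_j,x_{j+1})\le\rho(\nu)\quad\text{for every positive star with integer vertices.}\tag{7}$$

**Lemma 4.** *Let $\nu$ be a circulation of arcs shorter than $n$ that satisfies (7). There is a nonnegative combination $\nu'$ of proper positive stars with $\rho(\nu')=\rho(\nu)$ and $N_{\nu'}\ge N_\nu$.*

*Proof.* Represent an arc $(a,b)$ by the interval $J=[b,a+n]$. Then $N_\nu(i,j)$ is the weight of the intervals contained in $(j,i+n)$.

Let $B$ be a set of gaps whose complement is $B+n$. It has an odd number of maximal blocks per period. Write each block as the set of gaps in an interval $(j,i+n)$. The pairs $(i,j)$ are then the sides of one positive star. So (7) gives
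$$\nu\{J\bmod 2n:\text{ all gaps of }J\text{ lie in }B\}\le\rho(\nu).\tag{8}$$
These conditions define a rational polyhedral cone of circulations. We may therefore assume that $\nu$ has integer weights.

*A diagram.* Over each interval $J=[p,q]$ draw the parabolic strand $y=(t-p)(q-t)$, with multiple copies side by side. Add the images of these strands under the glide reflection $\Gamma(t,y)=(t+n,-y)$. Points where strands meet are *nodes*.

At each gap, as many upper strands start as lower strands end, and vice versa. So all generic vertical lines meet the same number $m$ of strands. Averaging over $t$ gives $m=|\nu|-2\rho(\nu)$.

*Crossing numbers.* Let $C$ be a $\Gamma$-invariant graph over the axis that avoids the nodes and the points $(g,0)$ for gaps $g$. Let $B$ be the set of gaps where $C$ is above the axis. The number of times $C$ crosses the upper strand over $J$ is at least
$$\#\{\text{endpoints of }J\text{ in }B\}-2\cdot\mathbf 1[\text{all gaps of }J\text{ lie in }B].$$
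Over a period $2n$, the first terms sum to $\sum_{g\in B}(v(g)+v(g-n))=|\nu|$. By (8), $C$ has at least $m$ crossings per period of $\Gamma$.

*Sorting.* Label the strands $1,\dots,m$ from bottom to top at a generic abscissa $t_0$, and sweep to $t_0+n$. At each node, redistribute the incoming labels so that they decrease from bottom to top. We claim that the final order is the reverse of the initial order.

Fix $h$. Say that a point is at level $l$ if $l$ strands lie below it. Let $u(l)$ be the least number of crossings of a left-to-right path, avoiding nodes, from level $h$ at $t_0$ to level $l$ at the current abscissa. Then $u(0)=h$, and $u(l)-u(l-1)$ is $-1$ if the label in position $l$ is at most $h$, and $+1$ otherwise.

This is true initially. At a node involving positions $l_1+1,\dots,l_2$, the intermediate values of $u$ are replaced by
$$\min\big(u(l_1)+l-l_1,\ u(l_2)+l_2-l\big).$$
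This puts the increments $+1$ below the increments $-1$, exactly as the sorting does.

If the final order were not reversed, we would have $u(m-h)<m$ for some $h$. The corresponding path would extend to a $\Gamma$-invariant graph with fewer than $m$ crossings per period. This proves the claim.

*The new stars.* Each label thus traces a $\Gamma$-invariant path, and these paths use each edge of the diagram once. Each path changes side an odd number $2k+1$ of times per period of $\Gamma$. Its maximal stretches in $\{y\ge0\}$ are the intervals of a proper positive $k$-star. When $k=0$ they give an arc of length $0$, which contributes nothing.

Whenever a path touches the axis from above at $g$ without crossing it, record also the interval $[g,g]$. There are equally many touches from above and from below at $g$. Hence there are equally many from above at $g$ and at $g+n$, and the recorded intervals pair up into digons.

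Let $\nu'$ be the resulting system. It has the same left endpoints and the same total length of intervals as $\nu$. So $\rho(\nu')=\rho(\nu)$.

Finally, take $I=(j,i+n)$ and draw the parabola over it, moved slightly to avoid the nodes. A new interval that starts in $I$ and ends beyond $I$ gives a path that leaves the region under this parabola. Two of our upper parabolas differ by an affine function. So the path can leave only along an old strand that starts in $I$ and ends beyond $I$, and each such strand serves only once. The number of these intervals has therefore not increased. Hence $N_{\nu'}(i,j)\ge N_\nu(i,j)$. ∎

*Proof of Theorem 2.* A positive $k$-star has $\rho=k$. So Lemma 4 replaces $\mu^+$ by stars with $\sum\tau_Sk(S)=f^+$, without increasing $D_{\mu^+}$. Treat $\mu^-$ in the same way by reflection, and keep $\mu^0$. The total is $f^++f^0+f^-=\ell$. ∎

## 4. Theorem A: reductions and the area bound

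We return to period $2$. Approximate $K$ and $Q$ from inside by smooth bodies of positive curvature, and approximate $\gamma$ uniformly by a smooth regular parametrization. If $F$ changes by at most $\eta$, the star inequalities persist with $\ell-3\eta$, since $2k+1\le3k$. So we may assume that all the data are of this smooth kind, with $0$ interior to $K$ and $Q$.

Next, reparametrize by an isotopy of the circle that brings $\gamma(0)$ and $\gamma(1)$ close together. Stop at the first moment when some digon has length $\ell$. The star inequalities survive. Indeed, a fixed polygon can become a star only at a moment when one of its steps equals $1$. Its length is then at least $k\ell$, by Lemma 1 and induction on $k$. After a shift of the parameter, $F(0,1)+F(1,2)=\ell$.

Theorem 2 now applies to $D(i,j)=F(i/n,j/n)$ and gives $\mu=\sum\tau_SS$. Gauges sum to zero against a circulation. Summing by parts over one period, we get
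$$\begin{aligned}\sum D(i,j)\,\mu_D(i+\tfrac12,j+\tfrac12)&\ge\sum D_\mu(i,j)\,\mu_D(i+\tfrac12,j+\tfrac12)\\&=\sum D(i,j)\,\mu(i-\tfrac12,j-\tfrac12)\\&\ge\sum\tau_S\,k(S)\,\ell=\ell^2 .\end{aligned}$$
The last inequality uses the stars $S+\frac12$, which have integer vertices.

As $n\to\infty$, the left side tends to $\iint_{\mathbb A}F\,F_{12}\,dx\,dy$, where subscripts denote partial derivatives. This integral equals $2|K||Q|$ by Santaló's formula, that is, by Stokes' theorem for $p\,dq\wedge d(p\,dq)$. Hence $2|K||Q|\ge\ell^2$.

## 5. Theorem A: embedding the ball

### The domain of a generating function

Put $\theta(x,y)=\sin\frac{\pi(y-x)}2$. A smooth function $F$ on $\mathbb A$ is *admissible* if it vanishes on $\partial\mathbb A$ and $F_{12}/\theta$ is smooth and positive on $\mathbb A$.

The billiard function is admissible. To see this, write $\gamma(y)-\gamma(x)=\theta V$ with $V$ smooth and nonzero. Then $\theta F_{12}$ is a smooth positive multiple of $-\det(V,\gamma'(x))\det(V,\gamma'(y))$. These determinants have opposite signs and vanish to exactly first order on $\partial\mathbb A$.

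Call $F$ *positive* if $F\ge\eta\theta$ for some $\eta>0$. Every admissible $F$ becomes positive after adding the gauge $g(y)-g(x)$, where $g(x)=\frac12\int_x^{x+2}F(x,z)\,dz$. Indeed, the result is the mean over $z\in\mathbb R/2\mathbb Z$ of $F(x,y)+F(y,z)-F(x,z)$. Each of these terms is an integral of $F_{12}$ over a rectangle.

The equation $F_2(x,y)+F_1(y,z)=0$ defines a diffeomorphism $\phi(x,y)=(y,z)$ of the open annulus $\mathbb A^\circ$. Near $\partial\mathbb A$ it changes the distance $t$ to the boundary by $O(t^2)$. So sums of $F$ along half-orbits diverge locally uniformly, and
$$T(x,y,s)=\big(\phi(x,y),\,s-F(x,y)\big)$$
generates a free proper action on $\mathbb A^\circ\times\mathbb R$. It preserves the contact form $\lambda=ds-F_1\,dx$.

Let $Y(F)$ be the quotient, and let $w(F)$ be the Gromov width of
$$W(F)=\big((0,1)\times Y(F),\ d(r\lambda)\big).$$
The number $w(F)$ is homogeneous of degree one. It is unchanged by gauges, by reparametrizations of the circle, and by $\dagger$.

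A compact ball in $W(F)$ lies over a compact part of $\mathbb A^\circ$. By Moser's argument, a slightly smaller ball persists under small smooth perturbations of $F$ near that part. We call this *stability*.

**Lemma 5.** *For the billiard function, $w(F)\le c_G(K\times Q)$.*

*Proof.* Apart from two gliding circles, $\partial(K\times Q)$ is filled by broken characteristics. The point $q$ runs from $\gamma(x)$ to $\gamma(y)$ with $p\in\partial Q$ fixed. Then $p$ runs along a chord of $Q$ with $q$ fixed. On the annulus of starting points, $p\,dq=-F_1\,dx$. The return map is $\phi$ and the action is $F$.

Off the gliding circles, the corner $\partial K\times\partial Q$ is a symplectic surface. Near a compact part $C$ of it, choose defining functions for the two faces with Poisson bracket $\pm1$. One is chosen freely, and the other is obtained by integrating along its flow. Their commuting flows give symplectic product coordinates in which $K\times Q$ is locally $C\times(\text{quadrant})$.

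Round off the vertex of the quadrant. This preserves the return map and lowers the action by a small constant $\eta$. The rounded hypersurface is a radial graph, transverse to the rays. The radial Liouville form differs from $p\,dq$ by an exact form, which only shifts the coordinate $s$. So the cone over this hypersurface, which lies in $K\times Q$, realizes the model for $F-\eta$ over any prescribed compact part of $\mathbb A^\circ$. Let $\eta\to0$ and use stability. ∎

### Two comparison principles

**Lemma 6.** *Let $F^u$, $0\le u\le1$, be a smooth family of admissible functions. Let $G^u$ be a smooth family of functions on $\mathbb A^\circ$ with*
$$R^u:=\partial_uF^u-G^u\circ\phi_u+G^u\le0 .$$
*Suppose that, on a fixed neighbourhood of each boundary circle, $R^u=0$ and $G^u$ depends only on $x$. Then $w(F^1)\le w(F^0)$.*

*Proof.* Make each $F^u$ positive by the gauge above, and absorb the gauge's $u$-derivative into $G^u$. Let $\chi:[0,1]\to[0,1]$ be smooth and nondecreasing, equal to $0$ near $0$ and to $1$ near $1$. On $0\le s\le F^u$ put
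$$H=G^u-R^u\chi(s/F^u).$$
It extends smoothly by $H\circ T-H=\partial_uF^u$. The form $\Theta=\lambda_u+H\,du$ is then $T$-invariant.

As in Gray's theorem, there is a unique vector field $X$ with $du(X)=1$, $\Theta(X)=0$ and $\iota_Xd\Theta=f\Theta$ for some function $f$. Evaluating on $\partial_s$ gives $f=-\partial_sH\le0$.

Near $\partial\mathbb A$ the map $\phi_u$ is independent of $u$, and $X=\partial_u-G^u\partial_s$. There a trajectory follows a single orbit of $\phi$ for a bounded length. Orbits have infinite length, so the flow exists for $0\le u\le1$ in both directions.

The flow gives a diffeomorphism $\Psi:Y(F^0)\to Y(F^1)$ with $\Psi^*\lambda_1=e^{\int f\,du}\lambda_0$. The factor is at most $1$, so $W(F^1)$ embeds in $W(F^0)$. ∎

**Lemma 7.** *If $F'\preceq F$ are admissible, then $w(F')\le w(F)$.*

*Proof.* Choose gauges with $F'$ positive and $F'\le F$. After shrinking $F'$ slightly, we may assume that $E=F-F'$ is positive too. Then $E_1E_2<0$ near $\partial\mathbb A$.

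Let $\psi$ be smooth and concave, with $\psi(t)=t$ near $0$ and $\psi(t)=\eta$ for $t\ge2\eta$. Put $\tilde F=F'+\psi(E)$. For small $\eta$,
$$\tilde F_{12}=(1-\psi')F'_{12}+\psi'F_{12}+\psi''E_1E_2>0\quad\text{on }\mathbb A^\circ .$$
Also $\tilde F\le F$, with equality near $\partial\mathbb A$. Lemma 6, with linear interpolation and $G=0$, gives $w(\tilde F)\le w(F)$.

As $\eta\to0$, we have $\tilde F\to F'$ smoothly on compact subsets of $\mathbb A^\circ$. Stability finishes the proof. ∎

### Smoothing circulations

Rescale the grid of Section 3 to spacing $1/n$. Let $\Phi$ be a smooth nondecreasing step from $0$ to $1$, with $\Phi'\le n+1$ and with $\Phi'$ compactly supported in $(-\frac1{2n},\frac1{2n})$. For a circulation $\mu$ define
$$F_\mu(x,y)=\rho(\mu)\Big(1-\frac{y-x}2\Big)-\sum_{(a,b)}\mu(a,b)\,\Phi(x-a)\big(1-\Phi(y-b)\big).$$
This function vanishes on $\partial\mathbb A$. Its mixed derivative is nonnegative and compactly supported in $\mathbb A^\circ$. Put
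$$w(\mu)=\inf_{\epsilon>0}w(F_\mu+\epsilon Z),$$
where $Z$ is any admissible function. By Lemma 7 this does not depend on $Z$.

Define $\xi$ by $\xi(0)=0$ and $\xi'(x)=\frac1n\sum_g\Phi'(x-g)$, where $g$ runs over the gaps. Up to gauge, $F_\mu(x,y)=\bar D_\mu(\xi(x),\xi(y))$. Here the bar denotes bilinear interpolation on grid squares and linear interpolation on the boundary triangles. Hence
$$D_{\mu'}\preceq D_\mu\ \Longrightarrow\ w(\mu')\le w(\mu).\tag{9}$$

For the grid restriction $D$ of the billiard function, the gradient of $\bar D$ converges uniformly to that of $F$. Both functions vanish on $\partial\mathbb A$, so $\bar D\le(1+o(1))F$. Also, $\xi$ is $(1+\frac1n)$-Lipschitz and tends to the identity, so $F(\xi(x),\xi(y))\le(1+o(1))F(x,y)$.

For the packing $\mu=\sum\tau_SS$ of Section 4, Lemmas 5 and 7 therefore give
$$w(\mu)\le(1+o(1))\,c_G(K\times Q)\qquad(n\to\infty).\tag{10}$$
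By (5), this packing also satisfies $v(g)=O(1/n)$.

### Turning stars into digons

**Lemma 8.** *Let $\mu$ be a combination of proper stars. Among the sides of its positive stars other than digons, choose a longest one, $(a,b)$. Subject to this, let the following side $(b,e)$ be as short as possible. Let $\mu'$ be obtained by moving the vertex $b$ of this star to $b'=b+1/n$. Then $w(\mu')\le w(\mu)$.*

*Proof.* The star is proper, so $b'\le a+1<e<a+2$.

Let $I$ be a short interval around $a+\frac1{2n}$ that misses the supports of all the functions $\Phi'(\cdot-g)$. Choose a circle diffeomorphism $h$ that stretches $I$ to length greater than $1$. Put $Z(x,y)=\theta(h(x),h(y))$ and
$$F^u=(1-u)F_\mu+uF_{\mu'}+\epsilon Z .$$

Let $\tau$ be the weight of the star, and let $\Lambda(y)=\Phi(y-b)-\Phi(y-b')\ge0$. With each term extended periodically,
$$\partial_uF^u=-\tau\Phi(x-a)\Lambda(y)+\tau\Lambda(x)\big(1-\Phi(y-e)\big).$$
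Take $G$ to be minus the second term. Writing $(y,z)=\phi_u(x,y)$, with $y$ lifted near $b$, we get
$$R^u=\tau\Lambda(y)\Delta,\qquad\Delta=1-\Phi(x-a)-\Phi(z-e).$$
The boundary conditions of Lemma 6 hold. It remains to exclude the case $\Lambda(y)>0$, $\Delta>0$.

In that case $\Phi(x-a)<1$ and $\Phi(z-e)<1$. The equation defining $\phi_u$ reads
$$\sum_i\tau_i\,\Phi'(y-b_i)\,\big[1-\Phi(x-a_i)-\Phi(z-e_i)\big]=\epsilon\big(Z_2(x,y)+Z_1(y,z)\big).\tag{11}$$
The sum runs over triples $(a_i,b_i,e_i)$ of consecutive vertices in $(1-u)\mu+u\mu'$, with weights $\tau_i$. Only triples with $b_i\in\{b,b'\}$ contribute.

Each such triple has $a_i>a$, or $e_i>e$, or $(a_i,e_i)=(a,e)$. For digons and negative stars this holds because $e_i\ge b+1>e$. For the other stars it follows from the choice of $(a,b,e)$.

In the first case $\Phi(x-a_i)=0$. In the second, $\Phi(z-e_i)=0$. In the third, the bracket equals $\Delta$. So the left side of (11) is nonnegative.

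On the other hand, $I\subset(x,y)$, and $z$ lies before $I+2$. So $h(y)-h(x)>1>h(z)-h(y)$. Both terms on the right side of (11) are then negative, a contradiction.

Lemma 6 therefore applies for every $\epsilon>0$. ∎

The lengthened side is now the unique longest one. So we can repeat Lemma 8 until it becomes $(a,a+1)$. Let $(p,a)$ and $(a+1,e)$ be its neighbours. Replace the arcs $(p,a)$ and $(a-1,e-2)$ by $(a-1,a)$ and $(p,e-2)$.

This preserves $\rho$ and does not decrease $N$. By (9) it does not increase $w$. It splits the $k$-star into a digon and a $(k-1)$-star, which is proper or trivial.

Continue until no positive stars other than digons remain. Then treat the negative stars by reflection. We obtain a combination $\nu$ of digons, of total weight $\ell$, with
$$w(\nu)\le w(\mu).\tag{12}$$
Each new digon uses up an unmoved vertex $a$ of an original star. So $\nu$ still satisfies $v(g)=O(1/n)$.

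### The ball

Let $m$ be a primitive of $\sum_gv(g)\Phi'(x-g)$, using the weights of $\nu$. Then $m(x+1)=m(x)+\ell$. Put $L=m(y)-m(x)$. The sum in the definition of $F_\nu$ is
$$\sum_gv(g)\,\Phi(x-g)\big(1-\Phi(y-1-g)\big).$$
It equals $\max(\ell-L,0)$ unless $x$ and $y-1$ lie in the same grid cell. In that case the error is $O(1/n)$, and $L=\ell+O(1/n)$. Therefore
$$F_\nu\succeq\tfrac\eta2\min(L,2\ell-L),\qquad\eta=1-O(1/n).$$

Put $\ell'=\eta\ell+2\epsilon$, and use $(\eta\,m(x)+2\epsilon x)/\ell'$ as the new parameter on the circle. Let $t$ be the difference of the new parameters of $y$ and $x$. Since $\theta\ge\min(y-x,2-y+x)$, we get
$$F_\nu+\epsilon\theta\succeq\tfrac{\ell'}2\min(t,2-t).$$
The right side dominates admissible functions $f(t)$ with $2f(1)$ arbitrarily close to $\ell'$.

For such a function, $T$ acts by $(x,t,s)\mapsto(x+t,\,t,\,s-f(t))$. Define $\alpha,\beta\in\mathbb R/\mathbb Z$ by $(x,s)=\alpha(-t,f)+\beta(2-t,f)$. Then
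$$\lambda=I_1\,d\alpha+I_2\,d\beta,\qquad I_1=f-tf',\qquad I_2=f+(2-t)f' .$$
The curve $(I_1,I_2)$ crosses the open quadrant from one axis to the other. Concavity of $f$ gives $I_1+I_2\ge2f(1)$ along it. So $W(f)$ contains
$$\{I_1,I_2>0,\ I_1+I_2<2f(1)\}\times\mathbb T^2$$
with its standard symplectic form. By Traynor's construction [Tr], this set contains a ball of every capacity less than $2f(1)$.

Lemma 7 now gives $w(\nu)\ge\eta\ell$. Together with (10) and (12),
$$(1-O(1/n))\,\ell\le w(\nu)\le w(\mu)\le(1+o(1))\,c_G(K\times Q).$$
Letting $n\to\infty$ proves Theorem A. ∎
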